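\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\mean}[1]{\langle#1\rangle_t}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\hxi}{\hat\xi}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Non-uniqueness for the 2D inhomogeneous Navier--Stokes system]{Non-uniqueness of Leray--Hopf solutions to the unforced 2D inhomogeneous Navier--Stokes system in a polygon}
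\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ladyzhenskaya--Lions--Prodi uniqueness theorem, which holds in every planar domain, is false in that generality for fluids of variable density. In any polygon with a sufficiently large re-entrant angle, there are initial data that generate two Leray--Hopf solutions. There is no external force, the viscosity is constant, the initial density is H\"older continuous and arbitrarily close to $1$, and the initial velocity is arbitrarily small in $H^1_0$. Both solutions are strong and satisfy the energy equality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

Let $\Omega\subset\R^2$ be a domain. An incompressible fluid with density $\rho$, velocity $u$, pressure $P$, and unit viscosity obeys
\begin{equation}\label{eq:ns}
\begin{cases}
\partial_t(\rho u)+\dive(\rho u\otimes u)-\Delta u+\nabla P=0 & \text{in }(0,\infty)\times\Omega,\\
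\partial_t\rho+\dive(\rho u)=0,\qquad \dive u=0 & \text{in }(0,\infty)\times\Omega,\\
u=0 & \text{on }(0,\infty)\times\partial\Omega,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}
\end{equation}
When $0<c_0\le\rho_0\le C_0$ and $u_0\in L^2_\sigma$, there exist global weak solutions satisfying
\begin{equation}\label{eq:energy}
\frac12\int_\Omega\rho(t)|u(t)|^2\dd x+\int_0^t\!\!\int_\Omega|\nabla u|^2\dd x\dd t'\le\frac12\int_\Omega\rho_0|u_0|^2\dd x
\end{equation}
(see \cite{Kaz,Lions}). They are called Leray--Hopf solutions. For constant density they are unique, by the theorem of Ladyzhenskaya \cite{Lad} and Lions--Prodi \cite{LP}, whose proof requires no regularity of $\partial\Omega$. The corresponding question for \eqref{eq:ns} was left open in \cite{Lions}.

Uniqueness for regular data goes back to Ladyzhenskaya and Solonnikov \cite{LS}. Densities that are only bounded were treated by Paicu, Zhang, and Zhang \cite{PZZ} in $\R^2$, and by Danchin and Mucha \cite{DM} in smooth bounded domains for $u_0\in H^1_0$. At the level of the energy, Hao, Shao, Wei, and Zhang \cite{HSWZ} and \v{S}kondri\'c \cite{Sko} proved uniqueness in $\R^2$. Crin-Barat, De Nitti, \v{S}kondri\'c, and Violini \cite{CDSV} showed that a Leray--Hopf solution is strong for positive times exactly when it satisfies the strong energy inequality, and they obtained a critical weak-strong uniqueness theorem. Extensions to density patches and to smooth bounded domains are due to Violini \cite{Vio} and Wang \cite{Wang}. In the negative direction, Li \cite{Li} constructed non-unique weak solutions with densities in $L^p$, $p$ close to $1$, and without an energy inequality.

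For rough densities, the positive results depend on the velocity being Lipschitz for $t>0$, which is used to compare two solutions of the transport equation. Nothing of the kind is needed when the density is constant. It is natural to ask whether this is a limitation of the method, and whether finite energy alone implies uniqueness in two dimensions. We prove that it does not.

\subsection{Main result}

A \emph{polygon} is a bounded Lipschitz domain whose boundary consists of finitely many segments. We let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$, and $A$ the Stokes operator.

\begin{theorem}\label{thm:main}
There is $\omega_*<2\pi$ with the following property. Let $\Omega$ be a polygon with an interior angle $\omega\in(\omega_*,2\pi)$, and let $\eps>0$. Then there exist a H\"older continuous $\rho_0$ and $u_0\in V$, with
\[
1\le\rho_0\le1+\eps,\qquad \norm{\nabla u_0}_{L^2}\le\eps,
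\]
for which \eqref{eq:ns} has two distinct global Leray--Hopf solutions. Both satisfy \eqref{eq:energy} with equality, and
\[
u\in L^\infty((0,\infty);V),\qquad \partial_tu,\,Au\in L^2((0,\infty);L^2),\qquad \nabla^2u,\,\nabla P\in L^2((0,\infty);L^{4/3}).
\]
\end{theorem}

\begin{remark}[Role of the assumptions]
The domain can be a quadrilateral. Data of the same size and regularity give a unique strong solution if $\rho_0$ is constant \cite{Lad,LP} or if the boundary is smooth \cite{DM}. Theorem \ref{thm:main} also shows that weak-strong uniqueness fails, and that neither the energy equality nor a Prodi--Serrin condition selects a solution.
\end{remark}

\begin{remark}[Limitations]
The last step of the proof is by contradiction, so the data are not explicit. We do not compute $\omega_*$. The mechanism needs two singular Stokes modes at the corner, which exist for $\omega$ larger than about $1.43\pi$, but our estimates require $\omega$ close to $2\pi$. The L-shaped domain is not covered.
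\end{remark}

\subsection{Strategy of proof of Theorem \ref{thm:main}}

Near the corner, $u\approx a_1(t)W_1(x)+a_2(t)W_2(x)$, where $W_1,W_2$ are steady Stokes flows, homogeneous of degree close to $1/2$. Their gradients are unbounded, so even a very weak flow stirs a small neighborhood of the vertex strongly. At time $t$, this neighborhood has radius $t^\gamma$ with $\gamma\approx3/2$, far below the viscous length $\sqrt t$. Using Wiener's Tauberian theorem, we show that the normalized amplitudes can be prescribed as functions of $\log t$, up to a small uniform error, by the choice of $u_0$. They then serve as two controls, although no force is applied.

The Lie algebra generated by $W_1,W_2$ is rich enough for these controls to produce a horseshoe with many branches. We place an excess density $\theta_n$ on particles that remain in the horseshoe throughout the $n$-th of a sequence of time intervals shrinking to $t=0$. A small displacement of this packet is multiplied by a large negative power of $t$, while the restriction to surviving particles costs only a small power of $t$ in mass. The displaced packet then perturbs the velocity through its inertia, and so displaces the next packet. Every stage has a net gain. A perturbation introduced at an arbitrarily early stage therefore reaches a fixed size by a fixed time, which is incompatible with uniqueness.

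Obtaining non-uniqueness from an instability concentrated at $t=0$ is an idea developed for the homogeneous equations in \cite{JS,ABC}, and with a lacunary sequence of scales in \cite{CP}. Here the Reynolds number is small and the instability is that of the particle paths. We borrow the notion of chaotic advection \cite{Aref}, the horseshoe \cite{Smale}, and the approximation of maps by controlled flows and polynomial shears \cite{AC,Tur}. See \cite{GH} for Lagrangian control of Stokes flows from the boundary. The energy estimate for the difference of two solutions follows the scheme of \cite{CDSV}.

\subsection{Outline of the paper}

Section \ref{sec:solutions} introduces the classes of solutions. In Section \ref{sec:signal} we prescribe the flow near the corner, and in Section \ref{sec:horseshoe} we construct the horseshoe and the packets. Section \ref{sec:growth} proves that perturbations grow. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}. Appendices \ref{app:stokes} and \ref{app:lie} contain elliptic estimates and the Lie bracket computation.

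\subsection{Notations}

We write $\norm{\cdot}_p$ for $L^p$ norms in space, $B_R$ for the ball of radius $R$ about $0$, $\nabla^\perp=(\partial_2,-\partial_1)$, and $\dot u=\partial_tu+u\cdot\nabla u$. As a matrix, $\nabla u$ is the Jacobian. In polar coordinates $(r,\varphi)$, let $\Gamma=\{|\varphi|<\omega/2\}$. After a rigid motion and a rescaling of \eqref{eq:ns}, we have $\Omega\cap B_4=\Gamma\cap B_4$. The symbol $\Gamma'$ denotes a subcone $\{|\varphi|\le\varphi_0\}$ with $\varphi_0<\omega/2$. Finally,
\[
\mean{f}=\Big(\int_{t/e}^t|f(t')|^2\frac{\dd t'}{t'}\Big)^{1/2},\qquad \Cone_\mu=\{v\in\R^2:|v_2|\le\mu v_1\}.
\]

\section{Notions of solutions}\label{sec:solutions}

\subsection{Leray--Hopf solutions}

A \emph{Leray--Hopf solution} is a pair $\rho\in L^\infty$, $u\in L^\infty_tL^2\cap L^2_tV$ which satisfies \eqref{eq:energy} and solves the initial value problem \eqref{eq:ns} weakly. The mass equation is tested against $C_c^\infty([0,\infty)\times\overline\Omega)$ and the momentum equation against $C^\infty_{c,\sigma}([0,\infty)\times\Omega)$. By \cite{DL}, applied to the extension of $u$ by zero, $\rho$ is the only bounded solution of the mass equation. It keeps the bounds of $\rho_0$ and propagates with speed at most $\norm{u(t)}_\infty$.

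\subsection{The Stokes system in a polygon}

Let $Gf\in V$ be the solution of $-\Delta v+\nabla\pi=f$, and let $G(x,y)$ be the Green matrix. We use the following known facts. For the first estimate in (S1) see \cite{MW}, and for the rest see \cite[Chapter 7]{Gri} and \cite[Section 5]{Dau}.
\begin{enumerate}[label=(S\arabic*)]
\item In a polygon, $\norm{Gf}_{W^{1,4}}\lesssim\norm{f}_{W^{-1,4}}$ and $\norm{Gf}_{W^{2,4/3}}+\norm{\nabla\pi}_{4/3}\lesssim\norm{f}_2$.
\item Let $3\pi/2<\omega<2\pi$. There are exponents $\frac12<\lambda_1<\lambda_2<1$ and no-slip solutions $W_i=\nabla^\perp\psi_i$ of the homogeneous Stokes system in $\Gamma$, homogeneous of degree $\lambda_i$, with the following property. If $v\in H^1(\Gamma\cap B_2)$ vanishes on $\partial\Gamma$ and solves the Stokes system with force $g\in L^2$, then
\[
v=c_1(v)W_1+c_2(v)W_2+v_{\rm reg},\qquad |c_1(v)|+|c_2(v)|+\norm{v_{\rm reg}}_{H^2(\Gamma\cap B_1)}\lesssim\norm{\nabla v}_2+\norm{g}_2.
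\]
\end{enumerate}
Here $\sin(\lambda_i\omega)=(-1)^i\lambda_i\sin\omega$. With $\lambda=\lambda_i$ and $s_\pm=\sin((1\pm\lambda)\omega/2)$, we have, up to constant factors,
\begin{align*}
\psi_1&=r^{1+\lambda}\big[(1-\lambda)s_-\cos((1+\lambda)\varphi)-(1+\lambda)s_+\cos((1-\lambda)\varphi)\big],\\
\psi_2&=r^{1+\lambda}\big[s_-\sin((1+\lambda)\varphi)-s_+\sin((1-\lambda)\varphi)\big].
\end{align*}
Both exponents tend to $1/2$ as $\omega\to2\pi$. We normalize $W_2(re_1)=r^{\lambda_2}e_1$, so that $\nabla W_2(e_1)=\operatorname{diag}(\lambda_2,-\lambda_2)$. By (S1) and Morrey's inequality,
\begin{equation}\label{eq:half}
|Gf(x)|\lesssim|x|^{1/2}\norm{f}_{W^{-1,4}}.
\end{equation}

\subsection{Strong solutions}

We may assume that $\eps$ is small in terms of $\Omega$. We call the data \emph{admissible} if $1\le\rho_0\le1+\eps$, $u_0\in V$, and $\norm{\nabla u_0}_2\le\eps$.

\begin{definition}
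A Leray--Hopf solution with admissible data is \emph{strong} if $\norm{\nabla u(t)}_2\le\eps$ for all $t$ and, with $\bar t=\min\{t,1\}$,
\begin{equation}\label{eq:strong}
\operatorname*{ess\,sup}_{t>0}\bar t\big(\norm{\partial_tu}_2^2+\norm{Au}_2^2\big)+\int_0^\infty\norm{\partial_tu}_2^2+\norm{Au}_2^2+\bar t\norm{\nabla\partial_tu}_2^2\dd t\le1.
\end{equation}
\end{definition}

Strong solutions can be tested against themselves, so they satisfy the energy equality. By (S1), they have the regularity stated in Theorem \ref{thm:main}. Their forward time translates are strong.

\begin{lemma}\label{lem:strong}
All admissible data generate a strong solution. If admissible data converge, weakly-$*$ for the densities and in $L^2$ for the velocities, then any corresponding strong solutions have a subsequence converging to a strong solution with the limit data. The velocities converge in $L^1((0,1);C^1(K))$ for every compact $K\subset\Omega$.
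\end{lemma}

\begin{proof}
Use the semi-Galerkin scheme on the eigenfunctions of $A$. By (S1), $\norm{u\cdot\nabla u}_2\lesssim\norm{\nabla u}_2\norm{Au}_2$. As long as $\norm{\nabla u}_2\le2\eps$, testing with $Au$ and $\partial_tu$ gives
\[
\norm{Au}_2\lesssim\norm{\partial_tu}_2,\qquad \tfrac{\mathrm d}{\mathrm dt}\norm{\nabla u}_2^2+\norm{\partial_tu}_2^2\le0.
\]
Hence $\norm{\nabla u}_2\le\eps$ for all times. Differentiating in time and testing with $\partial_tu$, we get
\begin{align*}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\norm{\sqrt\rho\,\partial_tu}_2^2+\norm{\nabla\partial_tu}_2^2
&=-\int\rho(\partial_tu\cdot\nabla u)\cdot\partial_tu-\int\rho u\cdot\nabla(\dot u\cdot\partial_tu)\\
&\lesssim\eps\norm{\nabla\partial_tu}_2^2+\eps^2\norm{Au}_2\norm{\nabla\partial_tu}_2,
\end{align*}
by (S1) and $H^1_0\subset L^{12}$. Multiplying by $\bar t$ and integrating yields \eqref{eq:strong}. These bounds make the velocities compact in $C([0,T];L^2)$, which allows us to pass to the limit in \eqref{eq:ns}. They also bound $\dot u$ in $L^{5/4}((0,1);L^4)$. So $u$ is bounded in $L^{5/4}((0,1);W^{2,4}_{\rm loc})$, and the last assertion follows by interpolation.
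\end{proof}

For a strong solution and $t\le1$, we have $\norm{u}_\infty\lesssim\norm{u}_4^{1/2}\norm{\nabla u}_4^{1/2}\lesssim t^{-1/4}$. By (S2), $\norm{|x|^{1/2}\nabla^2u}_{L^2(\Gamma\cap B_2)}\lesssim\norm{Au}_2$. Together with \eqref{eq:half}, this gives $\norm{u\cdot\nabla u}_{H^1(\Gamma\cap B_2)}\lesssim\norm{Au}_2^2$. Thus $\dot u$ has zero trace on $\partial\Gamma\cap B_2$, and
\begin{equation}\label{eq:D}
D(t)\coloneqq\norm{\dot u(t)}_{H^1(\Gamma\cap B_2)}\quad\text{satisfies}\quad\int_0^1tD(t)^2\dd t\lesssim1.
\end{equation}

\section{Prescribing the flow near the corner}\label{sec:signal}

Let $A_\Gamma$ be the Stokes operator on the closure of $C^\infty_{c,\sigma}(\Gamma)$ in $L^2$, and set $\mathcal S=(1+A_\Gamma)^{-1}C^\infty_{c,\sigma}(\Gamma)$. This set is dense in $D(A_\Gamma)$.

\begin{lemma}\label{lem:weight}
There is an absolute constant $q\in(0,1/4]$ such that, for every $\phi\in\mathcal S$,
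\[
\norm{|x|^qA_\Gamma e^{-tA_\Gamma}\phi}_2\le C_\phi\min\{1,t^{-1}\}.
\]
\end{lemma}

\begin{proof}
Let $|\arg z|\le3\pi/4$ and $v=(z+A_\Gamma)^{-1}g=\nabla^\perp\psi$, with $\psi=0$ on $\partial\Gamma$. Test the equation with $\nabla^\perp(m^2\bar\psi)$, where $m=(r/(1+\eta r))^q$. Poincar\'e's inequality on arcs gives $\norm{m\psi/r}_2\le2\norm{mv}_2$ and $\norm{mv/r}_2\le2\norm{m\nabla v}_2$. Therefore, with an absolute constant $C$,
\[
|z|\norm{mv}_2^2+\norm{m\nabla v}_2^2\le C\norm{mg}_2\norm{mv}_2+Cq\big(|z|\norm{mv}_2^2+\norm{m\nabla v}_2^2\big).
\]
Take $q$ small and let $\eta\to0$ to get $|z|\norm{r^qv}_2\lesssim\norm{r^qg}_2$. In particular $r^q\phi$ and $r^qA_\Gamma\phi$ lie in $L^2$. The claim follows from the contour formula for the semigroup.
\end{proof}

We fix
\[
\beta=\min\{q/4,10^{-3}\},\qquad\gamma=\tfrac32+\beta,\qquad\sigma_i=(2\gamma-1)(1-\lambda_i)-1.
\]
As $\omega\to2\pi$, we have $\sigma_i\to\beta$. We choose $\omega_*>3\pi/2$ such that, for $\omega>\omega_*$, we have $0<\sigma_i<1/4$ and Lemma \ref{lem:control} applies. The similarity variables are
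\[
\tau=\log t,\qquad y=t^{-\gamma}x,\qquad u(t,x)=t^{\gamma-1}U(\tau,y).
\]
For $\alpha\in\R^2$ we write $\alpha\cdot W=\alpha_1W_1+\alpha_2W_2$.

\begin{proposition}\label{prop:signal}
Let $\alpha\colon\R\to\R^2$ be bounded and uniformly continuous, and let $\delta>0$. There exist $u_0\in V$ with $\norm{\nabla u_0}_2\le\eps$, and a function $\alpha'$ with $|\alpha'-\alpha|\le\delta$ near $-\infty$, such that the following holds. Let $(\rho,u)$ be a strong solution with data $(\rho_0,u_0)$, where
\begin{equation}\label{eq:class}
0\le\rho_0(x)-1\le\min\{\eps,|x|\}.
\end{equation}
Given $\Gamma'$ and $c>0$, set
\[
\mathsf e(t)=\sup\Big\{\frac{|U-\alpha'\cdot W|}{|y|}+|\nabla_y(U-\alpha'\cdot W)|:\ y\in\Gamma',\ c\le|y|\le t^{-\gamma}\Big\}.
\]
Then $\mean{\mathsf e}\lesssim t^{\beta/2}$ for small $t$, uniformly in $\rho_0$ and in the solution.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A Tauberian argument.} Fix $i$, and let $\mathcal S_i$ consist of the elements of $\mathcal S$ with the same parity as $W_i$ under reflection in the bisector. For these, the other coefficient $c_{3-i}(e^{-tA_\Gamma}\phi)$ vanishes. Rescaling (S2) gives $|c_i(v)|\lesssim R^{-\lambda_i}(\norm{\nabla v}_2+R\norm{A_\Gamma v}_2)$ for all $R>0$. Hence
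\begin{equation}\label{eq:ci}
|c_i(e^{-tA_\Gamma}\phi)|\lesssim(1+t)^{-(1+\lambda_i)/2}\norm{\phi}_{D(A_\Gamma)}.
\end{equation}
Since $0<\sigma_i<\lambda_i$, the function $K_\phi(\tau)=t^{(\lambda_i-\sigma_i)/2}c_i(e^{-tA_\Gamma}\phi)$ belongs to $L^1(\R)$.

The Fourier transforms of the $K_\phi$, $\phi\in\mathcal S_i$, have no common zero. Otherwise there is $z$ with $\operatorname{Re}z=(\lambda_i-\sigma_i)/2$ such that
\[
\int_0^\infty t^{z-1}c_i(e^{-tA_\Gamma}\phi)\dd t=0
\]
for all $\phi\in\mathcal S_i$, and so for all $\phi\in D(A_\Gamma)$ by parity and \eqref{eq:ci}. If $\phi$ has compact spectral support in $(0,\infty)$, the integral is a nonzero multiple of $c_i(A_\Gamma^{-z}\phi)$. Such $\phi$ form a core that is invariant under $A_\Gamma^{z}$. Thus $c_i=0$ on $D(A_\Gamma)$. This is false for the field obtained by cutting off $\psi_i$.

By Wiener's theorem, the $K_\phi$ generate a dense ideal of $L^1(\R)$. Approximating a mollifier by a finite sum $\sum_jh_j*K_{\phi_j}$, with $h_j\in L^1$ real, we obtain bounded functions $g_j=\alpha_i*h_j$ such that $\norm{\alpha_i-\sum_jg_j*K_{\phi_j}}_\infty\le\delta/4$.

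\textbf{Step 2.} \emph{The linear solution.} Let $v_0$ be the sum over $i=1,2$ of
\[
\sum_j\int_{-\infty}^{s_0}g_j(s)e^{\sigma_is/2}\phi_j(e^{-s/2}x)\dd s,
\]
and let $v=e^{-tA_\Gamma}v_0$. Since $\sigma_i>0$, we have $\norm{v_0}_{H^1}\to0$ as $s_0\to-\infty$. By scaling,
\[
c_i(v(t))=t^{(\sigma_i-\lambda_i)/2}\alpha_i'(\tau),\qquad\alpha_i'=\sum_j(g_j\mathbf 1_{s\le s_0})*K_{\phi_j}.
\]
Thus $|\alpha'-\alpha|\le\delta$ near $-\infty$. The definition of $\sigma_i$ gives $\sum_ic_i(v(t))W_i(x)=t^{\gamma-1}\alpha'\cdot W(y)$. For $t\le1$, the spectral theorem and Lemma \ref{lem:weight} yield
\[
\norm{\nabla v}_2+t^{1/2}\norm{\partial_tv}_2+t\norm{\nabla\partial_tv}_2\lesssim1,\qquad\norm{|x|^q\partial_tv}_2\lesssim t^{(q-1)/2}.
\]
Write $v=\nabla^\perp\psi$ with $\psi=0$ on $\partial\Gamma$. Set $u_L=\nabla^\perp(\chi\psi)$, where $\chi\in C_c^\infty(B_3)$ equals $1$ on $B_2$, and $u_0=u_L(0)$. Fix $s_0$ so that $\norm{\nabla u_0}_2\le\eps$. The local $H^2$ estimate in $\Gamma\cap\{1<|x|<4\}$ shows that $u_L$ solves the evolutionary Stokes system in $\Omega$ with a force of $L^2$ norm $O(t^{(q-1)/2})$.

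\textbf{Step 3.} \emph{The error.} By \eqref{eq:class}, $|\rho(t,x)-1|\lesssim(|x|+\sqrt t)^q$. So $\tilde u=u-u_L$ vanishes at $t=0$ and solves
\[
\rho(\partial_t+u\cdot\nabla)\tilde u-\Delta\tilde u+\nabla\pi=F,\qquad\norm{F}_2\lesssim t^{(q-1)/2}.
\]
Here $F$ collects the force above, $(1-\rho)\partial_tu_L$, and $-\rho u\cdot\nabla u_L$. The energy estimate gives $\mean{\norm{\nabla\tilde u}_2}\lesssim t^{q/2}$.

In $\Gamma\cap B_2$, the field $\tilde u$ solves the steady Stokes system with force $g=\partial_tv-\rho\dot u$. We have $\norm{g}_2\lesssim t^{-1/2}$, and $\mean{\norm{g}_4}\lesssim t^{-1}$ by \eqref{eq:D}. By Lemma \ref{lem:pointwise} with $R=t^{(1+q)/2}$, the contribution of $\tilde u$ to $\mean{\mathsf e}$ is
\[
\lesssim t\,(Rt^{-\gamma})^{1/2}t^{-1/2}+R^{1/2}\lesssim t^{q/4-\beta/2}\le t^{\beta/2}.
\]
By the same lemma with $R=\sqrt t$, the contribution of $v_{\rm reg}$ is $O(t^{(1-\beta)/4})$.
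\end{proof}

\section{A horseshoe in similarity variables}\label{sec:horseshoe}

By Proposition \ref{prop:signal}, particles near the vertex approximately follow the control system
\begin{equation}\label{eq:model}
\frac{\mathrm dy}{\mathrm d\tau}=\alpha(\tau)\cdot W(y)-\gamma y.
\end{equation}
We call $\alpha=(0,\gamma)$ the \emph{rest control}. For this control the bisector is invariant, with dynamics $r'=\gamma(r^{\lambda_2}-r)$. The point $e_1$ is a sink with linearization $-\gamma\operatorname{diag}(1-\lambda_2,1+\lambda_2)$. Near it we use the coordinate $z=(y-e_1)/\ell$, with $\ell$ small, and the boxes $Q=[-4,4]^2$ and $Q_0=[-\frac12,\frac12]^2$.

\subsection{The interaction kernel}

The action of one packet on the next will be given by
\[
\mathsf n^d(x,y)=\Big[\big(W_2(x)\cdot\nabla_x+W_2(y)\cdot\nabla_y\big)G^d(x,y)-\nabla W_2(x)G^d(x,y)\Big]W_2(y),
\]
where $G^d(x,y)=G(dx,dy)$ and $0<d\le1/2$.

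\begin{lemma}\label{lem:kernel}
There is $\mu\in(0,1/4)$ such that the following holds for all small $\ell$, uniformly in $d$. If $z\in[\frac34,\frac94]\times[-\frac\mu2,\frac\mu2]$, $|z'|\le\frac\mu2$, and $v\in\Cone_\mu$, then the vector
\[
-\ell\,\nabla_y\mathsf n^d(e_1+\ell z,e_1+\ell z')\,v
\]
belongs to $\Cone_{1/2}$, and its first component is at least $\mu|v|$.
\end{lemma}

\begin{proof}
Let $G_0(z)=\frac1{4\pi}(-\log|z|\,\mathrm{Id}+z\otimes z/|z|^2)$ and $D_0=\nabla W_2(e_1)$. By Lemma \ref{lem:green}, the vector in question equals $\nabla\mathsf n_0(z-z')v+O(\ell|\log\ell||v|)$, where
\[
\mathsf n_0(z)=\big[(D_0z)\cdot\nabla G_0(z)-D_0G_0(z)\big]e_1.
\]
On the positive axis, $\mathsf n_0(z_1e_1)=\frac{\lambda_2}{4\pi}(\log z_1-2)e_1$. So $\partial_1\mathsf n_0=\frac{\lambda_2}{4\pi z_1}e_1$ there, and the claim follows by continuity.
\end{proof}

\subsection{Choice of the control}\label{ssec:control}

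The control is built from two kinds of blocks. Each is continuous and begins and ends at the rest value.

\emph{The stretching block.} Fix an integer $L$ such that $\Lambda=6L$ satisfies $\Lambda\ge8/\mu$ and $(\Lambda/2)^{\beta/100}\ge e^{50}$. Choose disjoint closed intervals $I_1,\dots,I_L\subset[1,2]$ of length $1/(2L)$. Let $f\colon\R\to[-\frac12,\frac72]$ be smooth, vanish on $[-\frac12,\frac12]$, and map each $I_i$ affinely onto $[0,3]$ with slope $\Lambda$. Set
\[
H(z)=\big(f(z_1)-10^{-2}z_2,\ 10^{-2}z_1\big).
\]
As $\ell\to0$, the rest flow over the time $\gamma^{-1}\log100$ converges, in the coordinate $z$, to a linear map $H_0$ with determinant $10^{-4}$. The map $H\circ H_0^{-1}$ is a composition of a shear and elements of $SL_2(\R)$. For small $\ell$, Lemma \ref{lem:control} approximates it by a composition of flows of $W_1$ and $W_2$. If these flows are run fast enough, the drift $-\gamma y$ is negligible.

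After smoothing the control, we obtain a block of duration $\tau_1\le4$ whose flow map is within $10^{-2}$ of $H$ in $C^1(Q)$. During the block, trajectories issued from $Q$ stay in a compact set $K_1\subset\Gamma$. We take $\ell$ so small that Lemma \ref{lem:kernel} applies as well, and that the rest flow has the following properties: it leaves $Q$ invariant and, for all large times, it maps $Q$ into $\{|z|\le\mu/4\}$ with a differential of norm at most $1/4$ that sends $\Cone_\mu$ into $\Cone_{\mu/2}$. This is possible because the rest field tends to its linearization in $C^1(Q)$.

\emph{The transfer block.} Fix $R_0$ large in terms of the stretching block, with $K_1\subset B_{R_0/4}$. Choose $\tau_2$ so large that the properties just listed hold at time $\tau_2$, and that the backward rest flow over time $\tau_2$ sends the segment $\{z\in[1,2]\times\{0\}\}$ into $\{|y|\ge2R_0\}$. Then choose $0<h\le\mu/4$ so small that this backward flow sends $[1,2]\times[-h,h]$ into $\{|y|>R_0,\ |\varphi|<\pi/8\}$, and that the forward differential along these trajectories sends $e_1$ into $\Cone_{1/2}$.

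The transfer block consists of the rest control for a time $\tau_2$, followed by a \emph{pulse}. During the pulse $\alpha_1=0$, $\alpha_2\ge\gamma$, and
\[
\int\alpha_2\dd\tau\le\delta,\qquad\int\alpha_2^2\dd\tau=M.
\]
The pulse thus barely moves the particles, but it has a large quadratic effect.

\emph{The schedule.} Set $T_1=1/2$, and define recursively
\[
k_n=\Big\lceil\frac\beta{100}\log\frac1{T_n}\Big\rceil,\qquad T_{n+1}<T_n^0<T_n^1<\dots<T_n^{k_n}=T_n,
\]
so that, in the variable $\tau$, a transfer block occupies $[T_{n+1},T_n^0]$ and a stretching block occupies each $[T_n^j,T_n^{j+1}]$. We use the rest control after $T_1$. The resulting $\alpha$ is bounded and uniformly continuous, and we take $u_0$ from Proposition \ref{prop:signal}. For large $n$,
\begin{equation}\label{eq:sizes}
T_{n+1}\ge T_n^{1+\beta},\qquad e^{20k_n}\le T_n^{-\beta/2},\qquad(\Lambda/2)^{k_n}\ge T_n^{-50}.
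\end{equation}

We only consider indices $n\ge n_0$ and times $t\le T_{n_0}$. The remaining parameters are chosen in the following order: $M$ large, $\delta$ small, and $n_0$ large. Constants denoted $C_*,c_*$ depend only on the choices made before $M$. Constants implicit in $\lesssim$ and $O(\cdot)$ may also depend on $M,\delta,u_0$, but not on $n_0$, the other indices, or the solution. A quantity is $o(1)$ if it tends to zero as $n_0\to\infty$, with the same uniformity.

\subsection{The packets}

Let $(\rho,u)$ be a strong solution with data $(\rho_0,u_0)$ satisfying \eqref{eq:class}, and let $X(t,a)$ be the path of the particle starting at $a$. Let $\chi$ be Lipschitz, with $0\le\chi\le1$, supported in $\bigcup_iI_i\times[-1,1]$, and equal to $1$ on $\bigcup_i(I_i\cap f^{-1}[\frac12,\frac52])\times[-\frac12,\frac12]$. Let $\chi_0$ be a cutoff supported in $[-h,h]$ and equal to $1$ on $[-\frac h2,\frac h2]$. Writing $z^j(a)$ for the $z$-coordinate of the particle at time $T_n^j$, we set
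\begin{equation}\label{eq:theta}
\theta_n(a)=\eta_n\,\chi_0(z_2^0(a))\prod_{j=0}^{k_n-1}\chi(z^j(a)),\qquad\eta_n=T_n^{10},\qquad E_n=\supp\theta_n.
\end{equation}
It is understood that $\theta_n=0$ unless $a$ is obtained by following a point of $[1,2]\times[-h,h]$ backward from time $T_n^0$.

\begin{lemma}\label{lem:packets}
The function $\theta_n$ is well defined, and the following hold for $a\in E_n$.
\begin{enumerate}[label=(\roman*)]
\item For $t\le T_{n+1}$, the particle lies in $\{|\varphi|\le\pi/4\}$ and $\frac12R_0T_{n+1}^\gamma\le|X|\le C_*T_{n+1}^\gamma$. Moreover, $\int_0^{T_{n+1}}\sup_{|x-X|\le|X|/10}|\nabla u|\dd t\le1$.
\item For $t\ge T_{n+1}$, the point $t^{-\gamma}X$ lies in a fixed compact set $K\subset\Gamma$. From time $T_{n-1}^0$ on, the particle is in $Q_0$ at the endpoints of all blocks.
\item If $a'\in E_{n+1}$ and $T_{n+1}^0\le t\le T_n$, then $|X(t,a)-X(t,a')|\ge c_*|X(t,a)|$.
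\item We have $\operatorname{Lip}\theta_n\le T_n^{-C_*}$ and $\int\theta_n\ge4^{k_n}\eta_nT_n^{2\gamma+\beta/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each block and near the trajectories described in Section \ref{ssec:control}, $U$ is within $C_*\delta+o(1)$ of $\alpha\cdot W$ in $L^1_\tau C^1_y$. The pulse changes flow maps by at most $C_*\delta$ in $C^1$. The actual maps are therefore as close as we wish to those of Section \ref{ssec:control}. Since $H$ sends $Q$ and $Q_0$ into their interiors, we get (ii), with $K$ independent of $M$ and $\delta$.

At time $T_{n+1}$ the particle is in $\{|y|>R_0,\ |\varphi|<\pi/8\}$. The integral of $|\alpha'|$ over any unit interval near $-\infty$ is bounded in terms of the stretching block alone. On the fixed ball of radius $\frac13|X(T_{n+1},a)|$ about $X(T_{n+1},a)$, Proposition \ref{prop:signal} thus gives
\[
\int_0^{T_{n+1}}\sup\Big(\frac{|u|}{|x|}+|\nabla u|\Big)\dd t\le CR_0^{\lambda_2-1}+o(1),
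\]
with $C$ independent of $R_0$. For $R_0$ large, the backward path stays well inside this ball down to $t=0$. This proves (i).

For $t\le T_{n+1}$, (iii) follows from (i) and $K_1\subset B_{R_0/4}$. Each later block has an endpoint at which the first particle has $z_1\ge1$ and the second is in $Q_0$. Gr\"onwall's inequality keeps them apart throughout that block.

The Lipschitz bound follows from the chain rule. For the mass, call a curve \emph{horizontal} if it is a graph over $[1,2]$ with slope at most $1$ and $|z_2|\le\frac12$. Each horizontal curve contains $L$ disjoint arcs in $\{\chi=1\}$ which a stretching block maps onto horizontal curves, expanding $z_1$ by at most $2\Lambda$. So the set of $z^0$ where all the cutoffs in \eqref{eq:theta} equal $1$ has area at least $h(L/2\Lambda)^{k_n}=h\,12^{-k_n}$. Since $X$ preserves area,
\[
\int\theta_n\ge c_*\eta_n12^{-k_n}(e^{-4k_n}T_n)^{2\gamma},
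\]
and we conclude by \eqref{eq:sizes}.
\end{proof}

By (i), the sets $E_n$ are disjoint, and $1+\sum_{n\ge n_0}\theta_n$ satisfies \eqref{eq:class}.

\section{Growth of perturbations}\label{sec:growth}

\subsection{Setting}\label{ssec:setting}

Fix $N>n_0$. In this section we assume that $(\rho,u)$ is a strong solution with initial velocity $u_0$ whose initial density consists of its own packets:
\begin{equation}\label{eq:fixed}
\rho_0=1+\sum_{n=n_0}^N\theta_n.
\end{equation}
At time $T_{N+1}$ we translate the $N$-th packet by $se_1$, with $s>0$, and leave the velocity unchanged. Let $(\r',u')$ be a strong solution on $[T_{N+1},\infty)$ with these data. For $a\in E_n$, let $X'(t,a)$ be the path of $u'$ starting from $X(T_{N+1},a)+s\mathbf 1_{n=N}e_1$. We set
\[
w=u'-u,\qquad\xi=X'-X,\qquad\hxi=t^{-\gamma}\xi,\qquad\Xi_n(t)=\max_{a\in E_n}\frac{|\xi(t,a)|}{|X(t,a)|},
\]
all extended by zero for $t<T_{N+1}$. We assume that
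\begin{equation}\label{eq:boot}
\Xi_n(t)\le\delta\qquad\text{for }n_0\le n\le N,\quad t\le T_{n_0}.
\end{equation}
By uniqueness for the mass equation, $\rho'-\rho=\sum_n\varrho_n$, with $\varrho_n=X'_\#\theta_n-X_\#\theta_n$. Packet $n$ is called \emph{active} for $t\ge T_{n+1}$, when $|X|\approx t^\gamma$, and \emph{waiting} before. We measure the perturbation by
\[
S(t)=\sup_{t'\le t}\ \sum_{n\text{ active at }t'}\eta_n\Xi_n(t').
\]
The basic equations are
\begin{gather}
\partial_t\xi=B\xi+w(t,X'),\qquad B=\int_0^1\nabla u(t,X+\sigma\xi)\dd\sigma,\label{eq:xi}\\
\partial_t(\rho'w)-\Delta w+\nabla\pi=g\coloneqq-\dive(\rho'u'\otimes w)-\rho'w\cdot\nabla u-\sum_n\varrho_n\dot u.\label{eq:w}
\end{gather}
Applying $G$ to \eqref{eq:w} gives
\begin{equation}\label{eq:split}
w=-\partial_t\zeta+Gg,\qquad\zeta\coloneqq G(\rho'w).
\end{equation}

\subsection{Estimates for the velocity}

Fix $\Gamma'$ and $c$ such that $Z_t=\{x\in\Gamma':ct^\gamma\le|x|\le1\}$ contains all the segments $[X,X']$.

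\begin{lemma}\label{lem:velocity}
For $t\le T_{n_0}$, with $S=S(t)$, we have
\begin{gather}
\sup_{t'\le t}\norm{w}_2+\norm{\nabla w}_{L^2((0,t);L^2)}\lesssim t^{5/2}S,\label{eq:E}\\
\int_0^t\Big(\norm{w}_8+\sum_{n\text{ waiting}}\norm{\varrho_n\dot u}_{W^{-1,4}}\Big)\dd t'\lesssim t^{25/8}S,\label{eq:wait}\\
\norm{\varrho_n\dot u}_{W^{-1,4}}\lesssim t^{5\gamma/4}D\,\eta_n\Xi_n\quad\text{for active }n,\label{eq:active}\\
\Big\langle\sup_{Z_t}\big(|\zeta|/|x|+|\nabla\zeta|\big)\Big\rangle_t+\sup_{Z_t}|\zeta(t)|/|x|\lesssim t^{2.05}S.\label{eq:zeta}
\end{gather}
Moreover, $\mathsf e'(t)=t\sup_{Z_t}|w|/|x|$ satisfies $\mean{\mathsf e'}=o(1)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The density differences.} We use the pointwise inequality
\[
|\phi(x)-\phi(x')|\lesssim|x-x'|\big(\mathcal M\nabla\phi(x)+\mathcal M\nabla\phi(x')\big),
\]
where $\mathcal M$ is the maximal operator over radii at most $2|x-x'|$ (see \cite{Haj}). Since $X$ and $X'$ preserve area, it gives
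\begin{equation}\label{eq:haj}
\Big|\int\varrho_n\phi\Big|\lesssim\eta_n\norm{\xi}_{L^p(E_n)}\norm{\nabla\phi}_{L^{p'}(\Gamma\cap B_R)},\qquad1<p<\infty.
\end{equation}
Here $R=1$ in general, and $R=C_*t^\gamma$ for an active packet, in which case $\norm{\xi}_{L^p(E_n)}\lesssim t^{\gamma+2\gamma/p}\Xi_n$. Taking $p=8$ and using $\norm{\nabla(\dot u\cdot\phi)}_{8/7}\lesssim D\norm{\phi}_{W^{1,4/3}}$, we obtain
\[
\norm{\varrho_n\dot u}_{W^{-1,4}}\lesssim\eta_n\norm{\xi}_{L^8(E_n)}D.
\]
This proves \eqref{eq:active}. Taking $p=4$ and using the Sobolev--Poincar\'e inequality in $\Gamma\cap B_R$, we get, for active $n$ and $\phi\in V$,
\begin{equation}\label{eq:local}
\Big|\int\varrho_n\dot u\cdot\phi\Big|\lesssim t^{2\gamma}D\,\eta_n\Xi_n\norm{\nabla\phi}_{L^2(\Gamma\cap B_{C_*t^\gamma})}.
\end{equation}

\textbf{Step 2.} \emph{Energy estimate.} Let $\mathcal E(t)$ be the left-hand side of \eqref{eq:E}. By interpolation, $\int_0^t\norm{w}_8\lesssim t^{5/8}\mathcal E$. For a waiting packet, \eqref{eq:xi} and Lemma \ref{lem:packets}(i) give $\norm{\xi}_{L^8(E_n)}\lesssim\int_0^t\norm{w}_8$. Hence
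\[
\sum_{n\text{ waiting}}\norm{\varrho_n\dot u}_{W^{-1,4}}\lesssim t^{5/8}D\,\mathcal E.
\]
Test \eqref{eq:w} with $w$. The term $\int\rho'(w\cdot\nabla u)\cdot w$ is absorbed, since $\eps$ is small. By \eqref{eq:local} and \eqref{eq:D}, we get $\mathcal E\lesssim t^{2\gamma-1/2}S+t^{1/8}\mathcal E$. This yields \eqref{eq:E}, and then \eqref{eq:wait}.

\textbf{Step 3.} \emph{Estimate of $\zeta$.} By (S1), $\norm{\nabla\zeta}_4+\norm{\zeta}_\infty\le C_\Omega\norm{w}_2$. Testing \eqref{eq:w} with $\zeta$ gives
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\norm{\nabla\zeta}_2^2+\norm{\sqrt{\rho'}w}_2^2=\langle g,\zeta\rangle.
\]
The first two terms of $g$ contribute at most $C_\Omega\eps\norm{w}_2^2$. By \eqref{eq:local} and H\"older's inequality, the active packets contribute $O(t^{5\gamma/2}DS\norm{w}_2)$. The waiting packets are controlled by \eqref{eq:wait}. Thus
\[
\norm{\nabla\zeta(t)}_2\lesssim(t^{13/4}+t^{25/8})S.
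\]
Apply Lemma \ref{lem:pointwise} with $R=t^{5/8}$. We have $[\zeta]_R\lesssim t^{5/2}S$ and $\mean{\norm{w}_4}\lesssim t^{9/4}S$. Since $\frac52+\frac5{16}-\frac\gamma2>2.05$, estimate \eqref{eq:zeta} follows.

Finally, apply the same lemma to $w$ with $R=t$. By \eqref{eq:strong} and \eqref{eq:E}, $\mean{[w]_R}\lesssim t^{-1/2}$. So $\mean{\mathsf e'}\lesssim t^{1-\gamma/2}$.
\end{proof}

\subsection{Estimates for the displacement}

Set $b=C_*(1+|\alpha|+\mathsf e+\mathsf e')$. On $Z_t$ we then have
\begin{equation}\label{eq:b}
|\nabla u|+\frac{|u|+|u'|}{|x|}\le\frac{b(t)}{t}.
\end{equation}
On a unit interval in $\tau$, we have $\int b\dd\tau\le C_*$ and $\int b^2\dd\tau\le C_*M$. If the pulses are excluded, then $\int b^2\dd\tau\le C_*$.

For $a\in E_n$, let $\Phi(t,t_1)$ be the solution matrix of $\partial_tv=(B-\gamma/t)v$, with $t_1\ge T_{n+1}$. By \eqref{eq:boot}, within a block it differs by at most $C_*\delta+o(1)$ from the differential of the flow of \eqref{eq:model}. In particular, $|\Phi|\le C_*$ within a block. After time $T_n$, every complete block contracts by at least one half, by Lemma \ref{lem:packets}(ii) and because $f=0$ on $[-\frac12,\frac12]$.

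\begin{lemma}\label{lem:crude}
Let $a\in E_n$ and $T_{n+1}\le t_1\le t$. If $t_1,t$ lie in the same block, or if $t_1\ge T_n$, then
\[
\hxi(t,a)=\Phi(t,t_1)\hxi(t_1,a)+O(S(t)).
\]
If $n<N$ and $t\le T_n^0$, then $\Xi_n(t)\lesssim S(t)$.
\end{lemma}

\begin{proof}
Evaluate all fields at $X'$. By \eqref{eq:xi} and \eqref{eq:split},
\begin{equation}\label{eq:xiz}
\tfrac{\mathrm d}{\mathrm dt}(\xi+\zeta)=B(\xi+\zeta)+F_0,\qquad F_0=-B\zeta+u'\cdot\nabla\zeta+Gg.
\end{equation}
The first two terms of $g$ have $W^{-1,4}$ norm $O(\norm{w}_8)$. Use \eqref{eq:half}, \eqref{eq:b}, and Lemma \ref{lem:velocity} on the intervals $[e^{-j-1}t,e^{-j}t]$ and sum over $j$. This gives $|\zeta|/|X|+\int_0^t|F_0|/|X|\dd t'\lesssim S(t)$. Both claims follow from Duhamel's formula, with Lemma \ref{lem:packets}(i) for the waiting period.
\end{proof}

We next isolate the effect of packet $n+1$ on packet $n$. For $a'\in E_{n+1}$ write $Y=X(t,a')$ and $Y'=X'(t,a')$, and define
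\[
J_{n+1}(t)=\int\theta_{n+1}(a')|\hxi(t,a')|\dd a'.
\]
Let $S^\flat(t)$ be defined like $S(t)$, with the packet $n+1$ omitted.

\begin{lemma}\label{lem:fine}
Let $n<N$ and $a\in E_n$. On $[T_{n+1}^0,T_n]$ there is a function $\tilde\xi=\xi+O(|X|S(t))$ such that
\begin{equation}\label{eq:fine}
\partial_t\tilde\xi=B\tilde\xi+\mathcal N+F,\qquad\int_{T_{n+1}^0}^t\frac{|F|}{|X|}\dd t'\lesssim t^{2.05}S(t)+S^\flat(t),
\end{equation}
where
\begin{align*}
\mathcal N&=\int\theta_{n+1}(a')\big[\mathsf n(X',Y')-\mathsf n(X',Y)\big]\dd a',\\
\mathsf n(x,y)&=\big[\big(u'(x)\cdot\nabla_x+u(y)\cdot\nabla_y\big)G(x,y)-BG(x,y)\big]u(y).
\end{align*}
Moreover, $|\mathcal N|\le C_*b^2t^{\gamma-2}J_{n+1}(t)$.
\end{lemma}

\begin{proof}
Let $\varrho=\varrho_{n+1}$ and $\theta'=X'_\#\theta_{n+1}$. From $\partial_t\varrho+\dive(\varrho u)=-\dive(\theta'w)$ we get
\[
\varrho\dot u=\partial_t(\varrho u)+\dive(\varrho u\otimes u)+\dive(\theta'w)u.
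\]
The last term has $W^{-1,4}$ norm $O(\norm{w}_8)$. Set $\Pi=G(\varrho u)$ and $\tilde\xi=\xi+(\zeta+\Pi)(t,X')$. The proof of \eqref{eq:active}, with $u$ in place of $\dot u$, and \eqref{eq:half} give $|\Pi(t,X')|\lesssim|X|S$. By Lemma \ref{lem:packets}(iii), $\Pi$ is smooth in $x$ near $X'$. Inserting the identity above in \eqref{eq:xiz}, we obtain the equation in \eqref{eq:fine} with
\[
\mathcal N=-B\Pi+u'\cdot\nabla\Pi-G\dive(\varrho u\otimes u),
\]
which is the stated expression.

The remainder $F$ is $F_0$ with $\varrho\dot u$ replaced by $\dive(\theta'w)u$. In the integral of $|F|/|X|$, the terms involving $\zeta$ give $O(t^{2.05}S)$. The terms covered by \eqref{eq:wait} give $O(t^{25/8-\gamma/2}S)$. The remaining active packets give $O(S^\flat)$, by \eqref{eq:active} and \eqref{eq:D}. Finally, Lemma \ref{lem:green} and \eqref{eq:b} give $|\nabla_y\mathsf n|\le C_*b^2t^{-2}$ on the segment $[Y,Y']$, and this bounds $\mathcal N$.
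\end{proof}

\subsection{Transfer from one packet to the next}

\begin{proposition}\label{prop:growth}
If $M$ is large, $\delta$ is small, and $n_0$ is large, then the following hold for $n_0\le n\le N$.
\begin{enumerate}[label=(\alph*)]
\item One of the cones $\pm\Cone_\mu$ contains $\hxi(T_n,a)$ for all $a\in E_n$.
\item We have $|\hxi(t,a)|\le C_1|\hxi(T_n,a)|$ for $t\in[T_n^0,T_n]$ and $a\in E_n$, where $C_1$ depends only on the stretching block.
\item We have $J_n(T_n)\ge T_n^{2\gamma+\beta}S(T_n)>0$ and $S(T_n^0)\le T_n^{20}S(T_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by descending induction. Let $n<N$; the case $n=N$ is treated in Step 5. Set
\[
T=T_{n+1},\qquad I=J_{n+1}(T)/T,\qquad\bar\Xi(t)=\sup_{t'\le t}\Xi_n(t'),\qquad v^j(a)=(T_n^j)^{-\gamma}\tilde\xi(T_n^j,a).
\]
By (c) for $n+1$,
\begin{equation}\label{eq:I}
I\ge T^{2+3\beta}S(T).
\end{equation}

\textbf{Step 1.} \emph{Negligible terms.} For $m\ge n+1$, Lemma \ref{lem:crude} gives
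\[
\eta_m\Xi_m(t)\lesssim S(T_m)+\eta_mS(t).
\]
We sum over $m$ using (c). For $t\le T_n$, this yields
\begin{equation}\label{eq:S}
S(t)\lesssim S(T)+\eta_n\bar\Xi(t),\qquad S^\flat(t)\lesssim T^{10}S(T)+\eta_n\bar\Xi(t).
\end{equation}
Since $2.05/(1+\beta)>2+3\beta$, we deduce from \eqref{eq:sizes} and \eqref{eq:I} that
\begin{equation}\label{eq:negl}
\int_{T_{n+1}^0}^t\frac{|F|}{|X|}\dd t'\le o(1)I+O(\eta_n\bar\Xi(t)).
\end{equation}
For $T\le t\le T_n$, Lemma \ref{lem:crude} applied to packet $n+1$ similarly gives
\begin{equation}\label{eq:emit}
\frac1T\int\theta_{n+1}\big|\hxi(t,a')-\Phi(t,T)\hxi(T,a')\big|\dd a'\le o(1)I+O(\eta_n\bar\Xi(t)).
\end{equation}
By Lemma \ref{lem:crude} and \eqref{eq:S}, $\bar\Xi(T_n^0)\lesssim S(T)$. So both right-hand sides are $o(1)I$ for $t\le T_n^0$.

\textbf{Step 2.} \emph{The pulse.} We claim that one of the cones $\pm\Cone_1$ contains all $v^0(a)$, $a\in E_n$, and that
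\begin{equation}\label{eq:v0}
c_*MI\le|v^0(a)|\le C_*MI.
\end{equation}
Apply Duhamel's formula to \eqref{eq:fine} on $[T_{n+1}^0,T_n^0]$. The initial value contributes $O(S(T_{n+1}^0))=o(1)I$ to $v^0$, and $F$ contributes $o(1)I$. There is no pulse in $[T_{n+1}^0,T]$. By (b) and Lemma \ref{lem:packets}(i), the contribution of $\mathcal N$ on this interval is at most
\[
C_*T^{-\gamma}J_{n+1}(T)\int_{T_{n+1}^0}^Tb^2t^{\gamma-2}\dd t\le C_*I.
\]
By \eqref{eq:emit}, its contribution between time $T$ and the start of the pulse is also at most $C_*I$.

During the pulse, the $z$-coordinates of the two packets lie in the ranges required by Lemma \ref{lem:kernel}. By (a), the vectors $\Phi(t,T)\hxi(T,a')$ all belong to the same cone $\pm\Cone_\mu$, and their lengths are comparable to $|\hxi(T,a')|$ with constants $c_*,C_*$. With $d=t^\gamma$, Proposition \ref{prop:signal} gives, for $y\in[Y,Y']$,
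\[
\big|t^2\nabla_y\mathsf n(X',y)-\alpha_2^2\,(\nabla_y\mathsf n^d)(X'/d,y/d)\big|\le C_*b\,(\delta b+\mathsf e+\mathsf e').
\]
Also $|\Phi(T_n^0,t)-\mathrm{Id}|\le C_*\delta+o(1)$. The contribution of the pulse to $v^0$ is $\int\Phi(T_n^0,t)\,t^{1-\gamma}\mathcal N\dd\tau$. By Lemma \ref{lem:kernel}, \eqref{eq:emit}, and $\int\alpha_2^2\dd\tau=M$, it is a vector of $\mp\Cone_{1/2}$ with length between $c_*MI$ and $C_*MI$, up to an error of size $(C_*\delta M+o(1))I$. The claim follows for $M$ large and $\delta$ small.

\textbf{Step 3.} \emph{Stretching.} We have $v^{j+1}=\Phi(T_n^{j+1},T_n^j)v^j+r^j$. There is no pulse in this block, so \eqref{eq:negl} and \eqref{eq:emit} give
\[
|r^j|\le C_*I+O(\eta_n\bar\Xi(T_n^{j+1})).
\]
By Lemma \ref{lem:crude} and \eqref{eq:S},
\begin{equation}\label{eq:barXi}
\bar\Xi(T_n^{j+1})\lesssim S(T)+\max_{i\le j}\sup_{E_n}|v^i|.
\end{equation}
Since $z^j(a)\in\supp\chi$, the matrix $\Phi(T_n^{j+1},T_n^j)$ is within $\frac1{20}$ of $\operatorname{diag}(\Lambda,0)$.

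Suppose, up to a sign, that $v^0\in\Cone_1$. We show by induction on $j$ that, for all $a\in E_n$,
\begin{equation}\label{eq:step}
v^{j+1}\in\Cone_{\mu/2},\qquad\tfrac\Lambda2v_1^j\le v_1^{j+1}\le2\Lambda v_1^j.
\end{equation}
The earlier steps and \eqref{eq:v0} give $v_1^j\ge c_*MI$ and $\sup_{E_n}|v^j|\le C_*4^j\inf_{E_n}|v^j|$. Since $\eta_n4^{k_n}=o(1)$ and $M$ is large, we get $|r^j|\le v_1^j$. Then \eqref{eq:step} follows from $\Lambda\ge8/\mu$.

\textbf{Step 4.} \emph{Conclusion.} Let $k=k_n$. By \eqref{eq:step}, \eqref{eq:sizes}, and \eqref{eq:I},
\[
\inf_{E_n}|v^k|\ge T_n^{-47}S(T),\qquad\sup_{E_n}|v^k|\le C_*4^k\inf_{E_n}|v^k|.
\]
Then \eqref{eq:S} and \eqref{eq:barXi} give $S(T_n)\lesssim\eta_n\sup|v^k|=o(1)\inf|v^k|$. Hence $\hxi(T_n,a)=v^k(a)+o(1)|v^k(a)|$, which proves (a). Assertion (b) follows from Lemma \ref{lem:crude} and the monotonicity of $v_1^j$. By Lemma \ref{lem:packets}(iv),
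\[
J_n(T_n)\gtrsim T_n^{2\gamma+\beta/2}\eta_n\sup|v^k|\gtrsim T_n^{2\gamma+\beta/2}S(T_n).
\]
Finally, $S(T_n)\gtrsim\eta_n\inf|v^k|\ge T_n^{-37}S(T)\gtrsim T_n^{-37}S(T_n^0)$. This proves (c).

\textbf{Step 5.} \emph{The case $n=N$.} Up to time $T_N$ only packet $N$ is active, so $S=\eta_N\bar\Xi$. Set $v^j=\hxi(T_N^j,a)$. By Lemma \ref{lem:crude} and the choice of $h$, we have $v^0\in\Cone_1$, and $|v^0|$ is comparable to $sT_{N+1}^{-\gamma}$. The same lemma gives the recursion of Step 3 with $r^j=O(\eta_N\bar\Xi(T_N^{j+1}))$. Hence \eqref{eq:step} holds, and Step 4 applies, with $|v^0|\gtrsim S(T_{N+1})$ in place of \eqref{eq:I}.
\end{proof}

\section{Application to non-uniqueness}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose, for contradiction, that all admissible data with H\"older continuous density generate only one strong solution. By Lemma \ref{lem:strong}, this solution depends continuously on such data. Fix $M,\delta,u_0,n_0$ as in Proposition \ref{prop:growth}.

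\textbf{Step 1.} \emph{A density made of its own packets.} Let $N>n_0$. Let $\mathcal D_N$ be the set of densities that satisfy \eqref{eq:class} and have Lipschitz constant at most $\sum_{n=n_0}^NT_n^{-C_*}$. It is compact and convex in $C(\overline\Omega)$. To $\rho_0\in\mathcal D_N$ we associate $1+\sum_{n=n_0}^N\theta_n$, where $\theta_n$ is defined by \eqref{eq:theta} from the strong solution with data $(\rho_0,u_0)$.

By Lemma \ref{lem:packets}, this maps $\mathcal D_N$ into itself. The map is continuous, because the paths involved stay in a fixed compact subset of $\Omega$, where the velocity depends continuously on $\rho_0$ in $L^1_tC^1_x$. Schauder's theorem gives a fixed point $\rho_0^N$. The corresponding solution $(\rho^N,u^N)$ satisfies \eqref{eq:fixed}.

\textbf{Step 2.} \emph{Choice of the perturbation.} Perturb $(\rho^N,u^N)$ as in Section \ref{ssec:setting}, and let
\[
m(s)=\max\{\Xi_n(t):\ n_0\le n\le N,\ t\le T_{n_0}\}.
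\]
By our assumption, $m(0)=0$, and $m$ is continuous as long as it stays below $2\delta$. Also $m(s)\ge c_*sT_{N+1}^{-\gamma}$. So there is $0<s_N\le C_*\delta T_{N+1}^\gamma$ with $m(s_N)=\delta$. Let $(\rho'^N,u'^N)$ be the corresponding solution. It satisfies \eqref{eq:boot}.

For $n>n_0$, Proposition \ref{prop:growth}(c) gives $S(T_n)\le S(T_{n-1}^0)\le T_{n-1}^{20}S(T_{n_0})$, while $\eta_n\ge T_{n-1}^{11}$. By Lemma \ref{lem:crude},
\[
\sup_{t\le T_{n_0}}\Xi_n(t)\lesssim\frac{S(T_n)}{\eta_n}+S(T_{n_0})\lesssim S(T_{n_0})\lesssim\eta_{n_0}\delta.
\]
For $n_0$ large this is smaller than $\delta$. The maximum is therefore attained on packet $n_0$:
\begin{equation}\label{eq:gap}
\max_{t\le T_{n_0}}\Xi_{n_0}(t)=\delta\qquad\text{for every }N>n_0.
\end{equation}

\textbf{Step 3.} \emph{The limit $N\to\infty$.} We have $\norm{\theta_n}_\infty\le T_n^{10}$ and $\operatorname{Lip}\theta_n\le T_n^{-C_*}$. By interpolation, $\rho_0^N$ is bounded in $C^\kappa(\overline\Omega)$ for some $\kappa>0$. Along a subsequence it converges uniformly to a H\"older continuous $\rho_0$.

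Since $T_{N+1}\to0$ and $s_N\to0$, the data $(\rho'^N,u'^N)(T_{N+1})$ also converge to $(\rho_0,u_0)$ in the sense of Lemma \ref{lem:strong}. By our assumption, $u^N$ and $u'^N(T_{N+1}+\cdot)$ have the same limit. Consequently, for every compact $K'\subset\Omega$,
\[
\int_{T_{N+1}}^{T_{n_0}}\norm{u'^N-u^N}_{C(K')}\dd t\longrightarrow0.
\]
The segments $[X,X']$ of packet $n_0$ lie in one such $K'$, independent of $N$, and $\nabla u^N$ is bounded in $L^1((0,1);C(K'))$. Since $\xi(T_{N+1},\cdot)=0$ on $E_{n_0}$, Gr\"onwall's inequality in \eqref{eq:xi} gives $\max_t\Xi_{n_0}(t)\to0$. This contradicts \eqref{eq:gap}.

Hence some admissible data with H\"older continuous density generate two distinct strong solutions.
\end{proof}

\appendix

\section{Stokes estimates near the corner}\label{app:stokes}

\begin{lemma}\label{lem:pointwise}
Let $v$ and $g$ be as in \textup{(S2)}, with norms taken over $\Gamma\cap B_2$. For $0<R\le1/2$ set $[v]_R=R^{-1}\norm{\nabla v}_2+\norm{g}_2$. If $x\in\Gamma'$, $|x|\le1$, and $r=\min\{|x|,R\}$, then
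\[
\frac{|v(x)|}{|x|}\lesssim\Big(\frac Rr\Big)^{1/2}[v]_R,\qquad|\nabla v(x)|\lesssim\Big(\frac Rr\Big)^{1/2}[v]_R+R^{1/2}\norm{g}_4.
\]
The same bounds hold for $v_{\rm reg}$ in place of $v$ on the left, with $(R/r)^{1/4}$ in place of $(R/r)^{1/2}$.
\end{lemma}

\begin{proof}
Rescaling (S2) and using $H^1\subset L^8$, we get
\[
|c_i(v)|\lesssim R^{1-\lambda_i}[v]_R,\qquad\norm{\nabla v_{\rm reg}}_{L^8(\Gamma\cap B_R)}\lesssim R^{1/4}[v]_R.
\]
Since $\frac12<\lambda_i<1$, the terms $c_i(v)W_i$ satisfy the stated bounds.

Take a ball of radius $cr$ about $x$, contained in $\Gamma$. The quadratic mean of $\nabla v_{\rm reg}$ on this ball is $\lesssim(R/r)^{1/4}[v]_R$. For $|x|\le R/2$ this follows from the $L^8$ bound, and otherwise from the bounds on $\nabla v$ and $c_i(v)$. The field $v_{\rm reg}$ solves the Stokes system with force $g$, so the interior $W^{2,4}$ estimate bounds $\nabla v_{\rm reg}(x)$ as claimed. The interior $H^2$ estimate bounds the oscillation of $v_{\rm reg}$ on the concentric ball of half the radius by $r(R/r)^{1/4}[v]_R$. Summing these oscillations along the segment from $0$ to $x$ completes the proof.
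\end{proof}

\begin{lemma}\label{lem:green}
If $x,y\in\Gamma'\cap B_1$ and $|x-y|\ge c(|x|+|y|)$, then $|\nabla_x^i\nabla_y^jG(x,y)|\lesssim|x|^{-i}|y|^{-j}$. Moreover, $G(dx,dy)-G_0(x-y)$ is bounded in $C^3$ for $x,y$ near $e_1$, uniformly in $0<d\le1/2$.
\end{lemma}

\begin{proof}
Hardy's inequality $\norm{v/|x|}_2\lesssim\norm{\nabla v}_2$ and the energy estimate give the scale-invariant bound $\norm{|x|^{-1}Gf}_2\lesssim\norm{|x|f}_2$. Rescale small balls about $x$ and $y$ to unit size. Each of the two kernels then defines a uniformly bounded operator on $L^2$ and solves the homogeneous Stokes system in each variable. Interior estimates in both variables give the claims.
\end{proof}

\section{The Lie algebra of the corner modes}\label{app:lie}

Let $\mathfrak g$ be the Lie algebra generated by $1,\psi_1,\psi_2$ under the Poisson bracket.

\begin{lemma}\label{lem:jets}
If $\omega$ is close enough to $2\pi$, every polynomial of degree at most $3$ is the third-order Taylor polynomial at $e_1$ of an element of $\mathfrak g$.
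\end{lemma}

\begin{proof}
The condition is open, so it suffices to treat $\omega=2\pi$. Write $\sqrt{x_1+ix_2}=p(1+im)$ with $p>0$, and let $s=m+m^3/3$. Up to constants, $\psi_1=p^3$ and $\psi_2=p^3m(s)$. The area form is $4p^3\dd p\dd s$, and $e_1$ corresponds to $(p,s)=(1,0)$. Up to a constant factor,
\[
\{p^iF(s),p^j\tilde F(s)\}=p^{i+j-4}(iF\tilde F'-jF'\tilde F).
\]
Repeated brackets with $\psi_1$ show that $p^{3-k}m^{(k)}(s)\in\mathfrak g$ for all $k\ge0$.

The function $m$ is odd, and it solves $(9s^2+4)m''+9sm'-m=0$, as one sees by writing $m=2\sinh\vartheta$ and $s=\frac23\sinh3\vartheta$. So the numbers $m_k=m^{(k)}(0)$ satisfy
\[
m_{k+2}=-\tfrac14(9k^2-1)m_k,
\]
and they are nonzero exactly for odd $k$.

A linear functional on $3$-jets at $(1,0)$ acts by
\[
p^{3-k}F(s)\longmapsto\sum_{j=0}^3P_j(k)F^{(j)}(0),
\]
where $P_j$ is a polynomial of degree at most $3-j$. Suppose that it annihilates $\mathfrak g$. Testing it on $p^{3-k}m^{(k)}$, for odd and for even $k$, gives the polynomial identities
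\[
P_0(k)=\tfrac14(9k^2-1)P_2(k),\qquad P_1(k)=\tfrac14\big(9(k+1)^2-1\big)P_3.
\]
Testing it on $1$ and $p^3$ gives $P_0(3)=P_0(0)=0$. Since $\deg P_2\le1$, we get $P_2=P_0=0$.

Finally, $m=s-\frac13s^3+\frac13s^5+O(s^7)$, so $\{p^3m,p^2m'\}=pF$ with
\[
F=3mm''-2(m')^2=-2-2s^2+\tfrac{40}3s^4+O(s^6).
\]
One more bracket with $p^3$ shows that $F'=-4s+\frac{160}3s^3+O(s^5)$ belongs to $\mathfrak g$. On this element the functional equals $-4P_1(3)+320P_3=177P_3$. Hence $P_3=P_1=0$.
\end{proof}

\begin{lemma}\label{lem:control}
Let $\omega$ be as in Lemma \ref{lem:jets}. Let $\Psi$ be a finite composition of elements of $SL_2(\R)$ and smooth shears $z\mapsto(z_1,z_2+g(z_1))$. Let $K\subset\R^2$ be compact and $\eta>0$. For all sufficiently small $\ell$, there is a finite composition of flows of $\pm W_1,\pm W_2$, defined on $e_1+\ell K$ with trajectories in $\Gamma$, which in the coordinate $z=(y-e_1)/\ell$ is within $\eta$ of $\Psi$ in $C^1(K)$.
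\end{lemma}

\begin{proof}
We may assume that the shears are polynomial. Then $\Psi$ is a composition of Hamiltonian flows of the monomials $z_2^2$ and $z_1^k$, $k\ge1$. For each such monomial $\mathsf p$, of degree $k$, there is $\psi\in\mathfrak g$ with $\psi(e_1+z)=\mathsf p(z)+O(|z|^{k+1})$. For $k\le3$ this is Lemma \ref{lem:jets}, and for larger $k$ it follows from $\{z_1^k,z_1^2z_2\}=kz_1^{k+1}$. As $\ell\to0$, the field $\ell^{2-k}\nabla^\perp\psi$, written in the coordinate $z$, tends to $\nabla^\perp\mathsf p$ in $C^\infty_{\rm loc}$. Hence, for small $\ell$, the map $\Psi$ is within $\eta/2$ of a composition of Hamiltonian flows of elements of $\mathfrak g$.

Now fix $\ell$. By the Lie--Trotter formulas for sums and commutators, each of these flows is a limit of compositions of flows of $\pm W_1,\pm W_2$, uniformly on compact subsets of its domain. Applying the formulas to the lifts of the fields to the tangent bundle gives convergence in $C^1$.
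\end{proof}

\end{document}
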